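\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\sn}{\mathbf S^{n-1}}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\te}{\theta}
\newcommand{\cm}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\ct}{\mathcal T}

\begin{document}

\title[Sharp $L^p$ ranges for rough singular integrals]
{Sharp $L^p$ ranges for singular integrals and maximal singular integrals with rough kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider homogeneous singular integrals, and their maximal truncations, under the logarithmic condition of Grafakos and Stefanov. In every dimension we enlarge the known range of $L^p$ boundedness. Apart from its endpoints, the new range is optimal in dimensions two and three. It is also optimal in higher dimensions when the exponent in the condition is large enough.
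\end{abstract}

\maketitle

\section{Introduction and statements of results}

Fix $n\ge2$ and a function $\Om\in L^1(\sn)$ with integral zero. For a Schwartz function $f$ put
$$
T^\ve_\Om f(x)=\int_{|y|>\ve}\frac{\Om(y/|y|)}{|y|^n}f(x-y)\,dy,
$$
and let $T_\Om f=\lim_{\ve\to0}T^\ve_\Om f$ and $T^*_\Om f=\sup_{\ve>0}|T_\Om^\ve f|$. We ask for which $p$ these operators are bounded on $L^p(\R^n)$ when $\Om$ has no smoothness.

Calder\'on and Zygmund \cite{CZ} obtained all $1<p<\infty$ for $\Om\in L\log L$. For $T_\Om$, Connett \cite{Co} and Ricci and Weiss \cite{RW} weakened this hypothesis to $\Om\in H^1(\sn)$. Grafakos and Stefanov \cite{GS} introduced conditions of a different kind, which we write as
\begin{equation}\label{GS}
\|\Om\|_\al=\sup_{\xi\in\sn}\int_{\sn}|\Om(\te)|\Big(\ln\frac e{|\te\cdot\xi|}\Big)^{1+\al}d\te<\infty,\qquad \al>0 .
\end{equation}
They proved that \eqref{GS} makes $T_\Om$ bounded for $(2+\al)/(1+\al)<p<2+\al$, and $T_\Om^*$ bounded in a smaller range when $\al>1$. They left the optimal ranges open. Fan, Guo and Pan \cite{FGP} extended the range for $T_\Om$ to
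\begin{equation}\label{FGP}
\Big|\frac12-\frac1p\Big|<\frac{\al}{2(1+\al)},
\end{equation}
and the range for $T_\Om^*$ to $(1+2\al)/(2\al)<p<1+2\al$ when $\al>1/2$. To our knowledge \eqref{FGP} has not been improved since.

Some restriction on $p$ is necessary. Grafakos, Honz\'\i k and Ryabogin \cite{GHR} gave counterexamples for $|1/2-1/p|>\al/(1+\al)$. Honz\'\i k \cite{Ho} gave counterexamples in the plane for $|1/2-1/p|>(3\al+1)/(6+6\al)$. For every $\al>0$ there is a gap between these results and \eqref{FGP}.

Our purpose is to close this gap in low dimensions and to narrow it in all others. Let
$$
\gamma_2=1,\qquad \gamma_n=\frac12+\frac1{2(n^2-3n+1)}\quad(n\ge3),
$$
so that $\gamma_3=1$ as well, and define
\begin{align*}
s_n(\al)&=\min\Big\{\frac{\gamma_n\,\al}{1+\al},\ \frac12-\frac{n-1}{(2n-1)(1+\al)}\Big\},\\
s_n^*(\al)&=\min\Big\{\frac{\al}{1+\al},\ \frac12-\frac{n-1}{(2n-1)(1+\al)}\Big\}.
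\end{align*}

\begin{theorem}\label{t1}
Let $\al>0$, and let $\Om$ have integral zero and satisfy \eqref{GS}. Then $T_\Om$ is bounded on $L^p(\R^n)$ whenever $|1/2-1/p|<s_n(\al)$.
\end{theorem}

This range is strictly larger than \eqref{FGP} for all $n\ge2$ and all $\al>0$. For instance, if $n=2$ and $\al\ge1/3$, the upper limit for $p$ moves from $2(1+\al)$ to $3(1+\al)$. Passing to the maximal operator costs nothing.

\begin{theorem}\label{t2}
Under the hypotheses of Theorem \ref{t1}, $T_\Om^*$ is bounded on $L^p(\R^n)$ whenever $|1/2-1/p|<s_n(\al)$.
\end{theorem}

In the opposite direction we have the following.

\begin{theorem}\label{t3}
For every $n\ge2$ and $\al>0$ there is an even function $\Om$, with integral zero and satisfying \eqref{GS}, such that $T_\Om$ is unbounded on $L^p(\R^n)$ whenever $|1/2-1/p|>s^*_n(\al)$.
\end{theorem}

For $n=2$ the exponents in Theorem \ref{t3} are those of \cite{GHR} and \cite{Ho}. The second exponent is new for $n\ge3$. Comparing $s_n$ with $s_n^*$ gives:

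\begin{corollary}
Let $n=2$ or $n=3$ and $\al>0$, or let $n\ge4$ and $\al\ge(n^2-3n+1)/(2n-1)$. Then $|1/2-1/p|<s_n^*(\al)$ is the largest open range in which \eqref{GS} implies the $L^p$ boundedness of $T_\Om$. The same is true for $T_\Om^*$.
\end{corollary}

Thus the optimal range depends on the dimension, and in the plane the two known counterexamples together are sharp. We do not decide the endpoints. When $n\ge4$ and $\al<(n^2-3n+1)/(2n-1)$, a gap between $s_n$ and $s_n^*$ remains.

The range \eqref{FGP} uses \eqref{GS} only through the size of a Fourier multiplier. But \eqref{GS} also says that the directions carrying $\Om$ are in general position at scales much coarser than the wavelength. For such directions we prove an incidence estimate of Szemer\'edi--Trotter type, Lemma \ref{inc} below, and this is the source of the gain. Section 2 reduces Theorem \ref{t1} to an estimate for line averages, which is proved in Section 3. Theorems \ref{t2} and \ref{t3} are proved in Sections 4 and 5.

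\section{Boundedness of singular integrals}

From now on $d=n-1$, $\be=1+\al$ and $p_n=\max(n,2n/d)$. Thus $p_2=4$, and $p_n=n$ for $n\ge3$. For $2\le p\le\infty$ let
$$
e(p)=\min\Big\{1-\frac1{\gamma_n}\Big(\frac12-\frac1p\Big),\ \frac{2+1/d}{p}\Big\}.
$$
This function is affine in $1/p$ on $[2,p_n]$ and on $[p_n,\infty]$, with $e(2)=1$, $e(p_n)=(2+1/d)/p_n$ and $e(\infty)=0$. For $p\ge2$, the hypothesis on $p$ in Theorem \ref{t1} says that $\be e(p)>1$.

We write $x=(u,v)\in\R^d\times\R$ and $\Sigma=\R^d\times[0,1]$. In this section and the next, $\te$ is a point of $[-1,1]^d$ and $\bar\te=(\te,1)$. For $h$ on $\R^d$ and $f$ on $\Sigma$ set
$$
h^\te(u,v)=h(u-v\te),\qquad X_\te f(u)=\int_0^1f(u+v\te,v)\,dv .
$$
Fix an even smooth $\varphi\ge0$, supported in the unit ball of $\R^d$, with integral one. Let $\varphi_r=r^{-d}\varphi(\cdot/r)$ and $\Pi_rh=h-\varphi_r*h$. On $\R^n$ these convolutions act in the variable $u$.

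\begin{proposition}\label{main}
Given $\ve>0$ and $2\le p<\infty$, there are $L$ and $C$ with the following property. Let $0<m<1/2$, $\Ga\ge1/m$ and $0<r\le\Ga^{-L}$. Let $\mu$ be a finitely supported positive measure on $[-1,1]^d$ such that $\|\mu\|\le1$ and
\begin{equation}\label{slab}
\mu\{\te:|\xi\cdot\bar\te|\le1/\Ga\}\le m\qquad\text{for all }\xi\in\sn.
\end{equation}
If $|a(\te)|\le1$, then the operator
$$
Sf=\int a(\te)\,(\Pi_r^2X_\te f)^\te\,d\mu(\te)
$$
has norm at most $Cm^{e(p)-\ve}$ on $L^p(\Sigma)$.
\end{proposition}

We assume this for now and prove Theorem \ref{t1}, starting from a decomposition in the manner of Duoandikoetxea and Rubio de Francia \cite{DR}. Normalize $\|\Om\|_\al=1$ and let $p\ge2$.

Choose a smooth radial $\psi$, supported in $1/8\le|x|\le1/2$, with $\sum_k\psi(2^{-k}x)=1$ for $x\ne0$. Put $\si_k(x)=\psi(2^{-k}x)\Om(x/|x|)|x|^{-n}$. Let $\Phi$ be a radial Schwartz function with $\widehat\Phi=1$ on $|\xi|\le1$ and $\widehat\Phi=0$ on $|\xi|\ge2$, and let $\widehat{\Phi_j}(\xi)=\widehat\Phi(2^j\xi)$. Then
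\begin{equation}\label{dec}
\si_k=\si_k*\Phi_{k-1}+\sum_{\la=1,2,4,\dots}\si_{k,\la},\qquad
\si_{k,\la}=\si_k*(\Phi_{k-2\la}-\Phi_{k-\la}),
\end{equation}
and $\widehat{\si_{k,\la}}$ is supported in $2^{\la-k}\le|\xi|\le2^{2\la-k+1}$. We claim that for every $\ve>0$,
\begin{equation}\label{single}
\|\si_{k,\la}*f\|_p\lesssim A\|f\|_p,\qquad A=\la^{-\be(e(p)-\ve)} .
\end{equation}

By dilation we may take $k=0$, and we may assume that $\la$ is large. Split $\si_0$ into $2n$ pieces according to the index and sign of the largest coordinate. A typical piece gives the operator
$$
\mathcal Af(x)=\int\omega(\te)\int\chi_\te(t)f(x-t\bar\te)\,dt\,d\te .
$$
Here $\omega(\te)=\Om(\bar\te/|\bar\te|)|\bar\te|^{-n}$, and $\chi_\te(t)=t^{-1}\psi(t\bar\te)1_{t>0}$ is smooth and supported in $(0,1/2]$, uniformly in $\te$.

Take $r=2^{-\la/2}$, $\Ga=r^{-1/L}$ and $m=(\ln\Ga)^{-\be}\approx\la^{-\be}$. By \eqref{GS}, the measure $|\omega|\,d\te$ has mass at most one and satisfies \eqref{slab}, even with $2/\Ga$ in place of $1/\Ga$. Concentrating its mass at the centers of small cubes and passing to the limit, we may apply Proposition \ref{main} to it. If $f$ is supported in $0\le v\le1/2$, then $\mathcal Af$ is supported in $\Sigma$, where
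$$
\mathcal Af=\int e^{2\pi iyv}\int\widehat{\chi_\te}(y)\,\omega(\te)\,(X_\te f_y)^\te\,d\te\,dy,\qquad f_y=e^{-2\pi iyv}f .
$$
Since $|\widehat{\chi_\te}(y)|\lesssim(1+y^2)^{-1}$, summing over strips shows that $\Pi_r^2\mathcal A$ has norm $O(A)$ on $L^p(\R^n)$.

Now let $\xi=(\eta,\xi_n)$ with $|\xi|\ge2^\la$. Either $|\eta|\ge|\xi|/(4n)$, or $|\xi\cdot\bar\te|\ge|\xi|/2$ for all $\te$. In both cases the multiplier of $\mathcal A-\Pi_r^2\mathcal A$ is $O(2^{-\la/2})$ at $\xi$. This operator is also bounded on $L^\infty$. Composing it with convolution by $\Phi_{-2\la}-\Phi_{-\la}$ and interpolating, we obtain \eqref{single}.

Next let $Z$ be a finite set of integers that are all congruent modulo $4\la$, and let $Uf=\sum_{k\in Z}\si_{k,\la}*f$. We show that
\begin{equation}\label{lac}
\|Uf\|_q\lesssim A\|f\|_q,\qquad q=p,\ p',
\end{equation}
by a sharp function argument of the kind used by Carbery \cite{Ca} and Seeger \cite{Se}. The Fourier supports of the terms are disjoint, so \eqref{single} for $p=2$ shows that every subsum has norm $O(A)$ on $L^2$. By duality it remains to treat $q=p>2$.

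Let $\cm$ be the Hardy--Littlewood maximal operator and let $F=\sup_{k\in Z}|\si_{k,\la}*f|$. Consider a dyadic cube $Q\ni x$ of side $2^l$.

For the terms with $k\le l-\la$, use the $L^2$ bound on $f1_{3Q}$. On the rest of $f$ use $|\si_{k,\la}(y)|\lesssim2^k|y|^{-n-1}$, valid for $|y|\ge2^k$. The mean over $Q$ of the modulus of their sum is then $O(A(\cm|f|^2)^{1/2}(x)+2^{-\la}\cm f(x))$. A term with $k\ge l+3\la$ oscillates on $Q$ by $O(2^{l+2\la-k}\cm F(x))$, because of its Fourier support. At most one term is left, and the mean of its modulus is $O(\cm F(x))$. Therefore
$$
(Uf)^\#\lesssim A(\cm|f|^2)^{1/2}+\cm F .
$$
Let $P_k$ be convolution with $\Phi_{k-2\la-1}-\Phi_{k-\la+1}$. It leaves $\si_{k,\la}$ unchanged, so
$$
\|F\|_p^p\lesssim A^p\sum_{k\in Z}\|P_kf\|_p^p\lesssim A^p\|f\|_p^p .
$$
The last step follows by interpolation between $p=2$ and $p=\infty$. The Fefferman--Stein inequality now gives \eqref{lac}.

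There are $4\la$ residue classes, and $\sum_\la\la A$ converges if $\be e(p)>1$ and $\ve$ is small. The functions $\si_k*\Phi_{k-1}$ in \eqref{dec} are dilates of one Schwartz function with integral zero, so they are handled by Calder\'on--Zygmund theory. Hence the finite sums $\sum_k\si_k*f$ are uniformly bounded on $L^p$ and $L^{p'}$. Fatou's lemma proves Theorem \ref{t1}.

\section{Boundedness of line averages}

We now prove Proposition \ref{main}. We may assume that $\ve$ is small. Since $\|S\|\le4$, we may also assume that $m$ is small in terms of $\ve$. Put $\ell=\ln(1/m)$. We write $A\lessapprox B$ for $A\le C_\ve m^{-C\ve}B$, where $C$ depends only on $n$. Condition \eqref{slab} passes to restrictions of $\mu$.

We use two published results. The first is Guth's endpoint multilinear Kakeya inequality \cite{Gu}, in the form given in \cite{BG} and \cite[Theorem 1]{CV}. Let $\nu$ be a finitely supported positive measure on unit vectors $e$, and let $\mathbf V_e$ be a union of lines parallel to $e$ with measurable cross section $V_e\subset e^\perp$. Then
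\begin{equation}\label{MK}
\int_{\R^n}\Big(\int|\det(e_1,\dots,e_n)|\prod_{k=1}^n1_{\mathbf V_{e_k}}\,d\nu^n\Big)^{1/d}dx\lesssim\Big(\int|V_e|\,d\nu\Big)^{n/d}.
\end{equation}
(The statement for tubes gives this by scaling and approximation.) The second is due to Di Plinio and Parissis \cite[Theorem 1]{DP}. For every finite set $\Theta\subset[-1,1]^d$,
\begin{equation}\label{DP}
\Big\|\sup_{\te\in\Theta}\int_{-1}^1|w(\cdot+t\bar\te)|\,dt\Big\|_2^2\lesssim_\ve(\#\Theta)^{1-1/d+\ve}\|w\|_2^2 .
\end{equation}

Our first lemma is the orthogonality supplied by \eqref{slab}.

\begin{lemma}\label{orth}
If $J$ is an interval with $|J|\ge\Ga^2\rho$, then
$$
\int_{\R^d\times J}\Big|\int(\Pi_\rho h_\te)^\te d\mu\Big|^2\lesssim m|J|\int\|h_\te\|_2^2\,d\mu .
$$
\end{lemma}

\begin{proof}
Majorize $1_J$ by a nonnegative function with integral $O(|J|)$ and spectrum in $[-1/|J|,1/|J|]$. By Plancherel's theorem in $u$ and the Cauchy--Schwarz inequality, the left side is at most a constant times
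$$
|J|\iint|\widehat{h_\te}(\eta)|^2\,|1-\widehat\varphi(\rho\eta)|^2\,\mu\{\te':|\eta\cdot(\te'-\te)|\le1/|J|\}\,d\eta\,d\mu(\te).
$$
If $|\eta|\ge\Ga/|J|$, the last factor is at most $m$ by \eqref{slab}. Otherwise $|1-\widehat\varphi(\rho\eta)|\lesssim1/\Ga\le m$.
\end{proof}

By duality,
\begin{equation}\label{L2}
\int\|\Pi_rX_\te f\|_2^2\,d\mu\lesssim m\|f\|_2^2,\qquad\text{and hence}\qquad\|Sf\|_2\lesssim m\|f\|_2 .
\end{equation}

To use \eqref{MK} we need transversal directions. Let $\La$ be an invertible linear map of $\R^n$. Call an $n$-tuple of vectors \emph{$(\La,c)$-transversal} if
$$
|\det(\La x_1,\dots,\La x_n)|\ge c\,|\La x_1|\cdots|\La x_n| .
$$
Call a measure $\nu$ \emph{$(\La,c)$-broad} if these tuples have $\nu^n$-measure at least $c\|\nu\|^n$. We identify $\te$ with $\bar\te$, and hyperplanes pass through the origin.

The next lemma is a broad--narrow alternative, in the spirit of \cite{BG}, adapted to an arbitrary measure. Its proof uses Clarkson's method of cuttings \cite{Cl} and the isotropic position of Forster \cite{Fo}.

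\begin{lemma}\label{shape}
There is $c_0=c_0(n)>0$, and for each $K\ge2$ there is $c=c(n,K)>0$, with the following property. Given a finitely supported positive measure $\bar\mu$ on $[-1,1]^d$, one can find
\begin{itemize}
\item[(i)] a family $\mathcal D$ of $O((K\ln K)^d)$ sets, each with $\bar\mu(D)\le\|\bar\mu\|/K$;
\item[(ii)] a list of at most $1/c$ invertible linear maps,
\end{itemize}
such that any finitely supported probability measure $\nu$ that gives mass at most $c_0$ to every $D\in\mathcal D$ and to every hyperplane is $(\La,c)$-broad for some $\La$ in the list.
\end{lemma}

\begin{proof}
Call $D(\xi,\xi')=\{x:(\xi\cdot x)(\xi'\cdot x)<0\}$ a wedge. Wedges have bounded Vapnik--Chervonenkis dimension. By the $\ve$-net theorem \cite{HW}, some set $\cR$ of $O(K\ln K)$ nonzero vectors meets every wedge of measure greater than $\|\bar\mu\|/K$. Add the standard basis to $\cR$.

The hyperplanes $x^\perp$, $x\in\cR$, cut $\R^n$ into pointed polyhedral cones. Choose a vector $\zeta$ in the interior of each cone. Let $\mathcal D$ consist of the wedges $D(\zeta,\xi)$, where $\xi$ spans an edge of the same cone. These wedges miss $\cR$, so they have measure at most $\|\bar\mu\|/K$. A complete flag of faces of a cone is determined, up to $2^n$ possibilities, by $d$ of the hyperplanes. This proves (i).

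If a wedge $D(\xi,\xi')$ misses $\cR$, then $\xi$ and $\xi'$ lie in one closed cone. Each is a nonnegative combination of at most $n$ edges of that cone. So the wedge is covered by $\zeta^\perp$ and $2n$ members of $\mathcal D$. For $\nu$ as in the statement we conclude that
\begin{equation}\label{wedge}
\nu(D)\le c_1:=(2n+1)c_0\quad\text{for every wedge $D$ that misses $\cR$.}
\end{equation}
Let $c_2=n!/(4n^n)$, and choose $c_0$ so that $n^3c_1\le c_2/2$.

Since hyperplanes have mass less than $1/n$, the function $\int\ln|\La_0x|\,d\nu$ tends to infinity as $\La_0\to\infty$ in $SL_n(\R)$. Apply a minimizing $\La_0$, and rescale all vectors, including those of $\cR$, to unit length. The minimality gives $\int x\otimes x\,d\nu=\mathrm{Id}/n$. Consequently $\int\det^2d\nu^n=4c_2$, so the tuples with $|\det|\ge c_2$ have probability at least $c_2$. Also
\begin{equation}\label{iso}
\nu\{|\xi\cdot x|\ge1/(2n)\}\ge1/(2n)\qquad\text{for all }\xi\in\sn .
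\end{equation}

By comparing measures on the sphere, we find a unit vector $\xi'$ with $|\xi'\cdot x|\ge4n\eta$ on $\cR$, where $\eta=\eta(n,K)>0$. Suppose that $|\xi\cdot x|\le\eta$ on $\cR$ for some unit $\xi$. Then the wedge $\{4n|\xi\cdot x|>|\xi'\cdot x|\}$ misses $\cR$ and contains the set in \eqref{iso}, contrary to \eqref{wedge}. So $\cR$ is not within $\eta$ of any hyperplane, and it contains a basis with determinant at least $\eta^n$ in modulus.

Let $y=(y_1,\dots,y_n)$ be the coordinates in this basis. There is $C_0=C_0(n,K)>1$ such that every tuple with $|\det|\ge c_2$ satisfies, for some permutation $\pi$,
\begin{equation}\label{perm}
C_0|\det(y^{(1)},\dots,y^{(n)})|\ge\prod_k|y^{(k)}|,\qquad C_0|y^{(k)}_{\pi(k)}|\ge|y^{(k)}|\quad(1\le k\le n).
\end{equation}

It remains to rescale the coordinates so that they come from a fixed list. For $i<j$, let $\mathcal S_{ij}$ be the set of values in $(0,\infty)$ taken by $|y_i/y_j|$ on $\cR$. A set $\{a<|y_i/y_j|<b\}$ is a union of two wedges. By \eqref{wedge}, it has mass at most $2c_1$ if $(a,b)$ misses $\mathcal S_{ij}$. In particular $\mathcal S_{ij}$ is not empty.

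Call the pair $i,j$ \emph{near} if some $s\in\mathcal S_{ij}$ lies in $[1/C_0,C_0]$, and in that case let $I_{ij}=[s/C_0,sC_0]$. Otherwise let $I_{ij}$ be the closure of the component of $(0,\infty)\setminus\mathcal S_{ij}$ that contains $1$, and discard the points for which $|y_i/y_j|$ lies in this component. The discarded points have total mass at most $n^2c_1$.

The conditions $t_i/t_j\in I_{ij}$ and $t_n=1$ define a polyhedron in the variables $\ln t_i$. It contains the origin and contains no line, so it has a vertex $t$. Let $\La$ be the map with components $z_i=y_i/t_i$. At the vertex, $d$ independent equations hold of the form $|z_i(x)/z_j(x)|\in\{1/C_0,1,C_0\}$, with $x\in\cR$. Together with the choice of basis, they determine $\La$ in the original coordinates, up to signs and a scalar factor. This gives the list in (ii), which does not depend on $\nu$.

Finally, take a tuple that satisfies \eqref{perm} and has no discarded member. Such tuples have probability at least $c_2/2$. Let $y=y^{(k)}$, $i=\pi(k)$ and $j\ne i$, so that $|y_j/y_i|\le C_0$. If the pair is near, then $t_j/t_i\ge C_0^{-2}$. If it is not, then $|y_j/y_i|\le t_j/t_i$, because $y$ was not discarded. In both cases $|z_j|\le C_0^3|z_i|$. Hence $|z^{(k)}|\lesssim_K|y^{(k)}|/t_{\pi(k)}$, and the first part of \eqref{perm} shows that the tuple is $(\La,c)$-transversal.
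\end{proof}

The next two lemmas have a common setting. We are given sets $U_\te\subset\R^d$ of finite measure, each with density at most $\ka$ in every dyadic cube of side $\rho$. We are also given an interval $J$ with $|J|\ge\Ga^{n+4}\rho$ and a number $M$ with $\|\mu\|\le M\le2$. Put
\begin{gather*}
\mathbf U_\te=\{(u,v):u-v\te\in U_\te\},\qquad I=|J|\int|U_\te|\,d\mu,\\
d\nu_x(\te)=1_{\mathbf U_\te}(x)\,d\mu(\te),\qquad H(x)=\|\nu_x\| .
\end{gather*}
We shall enlarge the sets $\mathbf U_\te$, apply orthogonality to the enlarged sets, and apply \eqref{MK} at the smaller scales. The separation of high and low frequencies here is like that of Guth, Solomon and Wang \cite{GSW}.

\begin{lemma}\label{broad}
Let $\tau\ge\ell^2\max(m,\ka M)$, and let $m$ be small in terms of $c$. Let $F$ be the set of $x\in\R^d\times J$ such that $H(x)\ge\tau$ and $\nu_x$ is $(\La,c)$-broad. Then
$$
|F|\lesssim_c\ell\, m\,(\ka M/\tau)^{1/d}\,\tau^{-2}I .
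$$
\end{lemma}

\begin{proof}
Assume that $F\ne\emptyset$, so that $\tau\le M$, and normalize $\|\La\|=1$. There is a unit vector $\xi$ with $|\La x|\ge|\xi\cdot x|$ for all $x$. Since $nm<c\tau$, \eqref{slab} gives a transversal tuple with all $|\La\bar\te_k|\ge1/\Ga$. Thus $|\det\La|\gtrsim c\,\Ga^{-n}$, and $\|\La^{-1}\|\le\Ga^{n+1}$. Put $\rho_1=\Ga^{n+1}\rho$.

By a ball or a cube in $\R^n$ we now mean one in the coordinates $\La x$. A ball of radius $t$ contains a Euclidean ball of radius $t$, and it has Euclidean diameter at most $2\Ga^{n+1}t$. In particular $\mathbf U_\te$ has density $O(\ka)$ in balls of radius comparable to $\rho$.

Let $\delta=c/(2n)$ and $\ka'=C_1\ell\ka M/\tau$, where $C_1=C_1(c)$ is large. Then $\ka\le\ka'<1$ and $\ka'/\ka\le1/m$. Let $w_\te(x)$ be the minimum of $\ka'$ and the supremum of the densities of $\mathbf U_\te$ in open balls of radius at most $\rho$ containing $x$. This function is constant in the direction $\bar\te$, so $w_\te=h_\te^\te$ for some $h_\te$. For every cube $P\subset\R^d$ of side $\rho_1$, the weak type $(1,1)$ inequality gives
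$$
|\{h_\te>t\}\cap P|\lesssim|U_\te\cap CP|/t .
$$
Integrating in $t$, we get $\varphi_{\rho_1}*h_\te\lesssim\ell\ka$ and $\|h_\te\|_2^2\lesssim\ka'|U_\te|$.

Consider the open set $O=\{\int w_\te\,d\mu>\delta\ka'\tau\}$. By Lebesgue's theorem it contains almost all of $F$. Since $\ell\ka M=\ka'\tau/C_1$, on $O$ we have $\int(\Pi_{\rho_1}h_\te)^\te d\mu\ge\delta\ka'\tau/2$. Lemma \ref{orth} yields
\begin{equation}\label{O}
|O\cap(\R^d\times3J)|\lesssim_c\frac{mI}{\ka'\tau^2}.
\end{equation}

Decompose $O$ into the maximal dyadic cubes $P\subset O$ of side at most $\rho/(10n)$. Those that meet $F$ lie in $\R^d\times3J$. Let $\Delta_\te$ be the density of $\mathbf U_\te$ in the ball concentric with $P$ whose radius is $4\sqrt n$ times the side of $P$. Either the parent of $P$ contains a point outside $O$, or $P$ has the largest allowed size and $\Delta_\te\lesssim\ka$. In both cases
$$
\int\min(\ka',\Delta_\te)\,d\mu\le\delta\ka'\tau .
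$$
So the set $\Theta=\{\te:\Delta_\te<\ka'\}$ satisfies $\mu(\Theta^c)\le\delta\tau$ and $\int_\Theta\Delta_\te\,d\mu\le\ka'\tau$.

For $x\in F\cap P$, the transversal tuples in $\Theta^n$ have $\nu_x^n$-measure at least $(c-n\delta)H(x)^n\ge c\tau^n/2$. In the coordinates $\La x$, the lines of $\mathbf U_\te$ that meet $P$ have a cross section of measure $O(\Delta_\te|P|^{d/n})$. Applying \eqref{MK} to these lines for $\te\in\Theta$, we find
$$
\tau^{n/d}|F\cap P|\lesssim_c(\ka'\tau)^{n/d}|P| .
$$
Sum over $P$ and use \eqref{O}.
\end{proof}

We can now remove the broadness hypothesis.

\begin{lemma}\label{inc}
If $M\le1$ and $\tau\ge m^{-\ve}\max(m,\ka M)$, then
$$
|\{x\in\R^d\times J:H(x)>\tau\}|\lessapprox m\,\ka^{1/d}M\,\tau^{-p_n}I .
$$
\end{lemma}

\begin{proof}
We may assume that $\tau\le M$ and $I>0$. Fix $K=K(\ve)$ so large that $1/c_0\le K^{\ve/4}$ and the family in Lemma \ref{shape} has at most $K^{d+\ve}$ members. Let $d\bar\mu=(1/M+|J||U_\te|/I)\,d\mu$, so that $\|\bar\mu\|\le2$.

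Build a tree of sets with root $[-1,1]^d$. The children of $D$ are its intersections with the sets given by Lemma \ref{shape} for $\bar\mu|_D$. Generation $g$ has at most $K^{(d+\ve)g}$ members, and each satisfies
$$
\mu(D)\le2K^{-g}M,\qquad|J|\int_D|U_\te|\,d\mu\le2K^{-g}I .
$$

Let $H(x)>\tau$. Starting at the root, pass from $D$ to a child $D'$ with $\nu_x(D')>c_0\nu_x(D)$ for as long as this is possible. In generation $g$ we have $\nu_x(D)\ge\tau_g:=K^{-\ve g/4}\tau$. It follows that
$$
K^{(1-\ve/4)g}\le2M/\tau\le2/m .
$$
So the process stops, with $g\lesssim\ell$, $K^g\lessapprox M/\tau$ and $\tau_g\ge m^{\ve/2}\tau$. Hyperplanes have $\nu_x$-measure at most $m\le c_0\tau_g$. By Lemma \ref{shape}, the restriction of $\nu_x$ to the last set $D$ is broad for one of the maps in the list of $D$.

Apply Lemma \ref{broad} to $\mu|_D$, with $\tau_g$ and $2K^{-g}M$ in place of $\tau$ and $M$. Summing over $D$ and over the lists, we bound the measure in question by
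$$
\lessapprox\sum_gK^{(d-1-1/d)g}\,m\,(\ka M/\tau)^{1/d}\tau^{-2}I
\lessapprox m\,\ka^{1/d}(M/\tau)^{\max(1,d-1)}\tau^{-2}I .
$$
This suffices, since $\tau\le M\le1$ and $2+\max(1,d-1)\le p_n$.
\end{proof}

Our last lemma deals with the coarse scales. Let $|f|\le1_G$, where $G\subset\Sigma$ has finite measure, and put $g_\te=\Pi_rX_\te f$. Thus $|g_\te|\le2$. Let $R$ be a power of two with $\Ga^2r\le R\le1$. Below, $Q$ denotes a dyadic cube of side $R$ in $\Sigma$, and $T$ denotes a dyadic cube of side $R$ in $\R^d$.

Write $Q\sim(T,\te)$ if $u-v\te\in T$ for some $(u,v)\in3Q$. For fixed $\te$, each $Q$ is related to $O(1)$ cubes $T$, and each $T$ is related to about $1/R$ cubes $Q$. Given families $\ct_\te$ of cubes $T$, define their \emph{multiplicity} by
$$
N(x)=\mu\{\te:Q\sim(T,\te)\text{ for some }T\in\ct_\te\},\qquad x\in Q .
$$

\begin{lemma}\label{coarse}
If $\int_T|g_\te|^2\ge E|T|$ for all $\te$ and all $T\in\ct_\te$, where $E>0$, then
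$$
\int_\Sigma N^2\lessapprox(m/E)^{n/d}|G| .
$$
\end{lemma}

\begin{proof}
We may assume that $E\le4$. Put $\eta_0=C_2m/E\ge m$, where $C_2$ is a large constant. Let $Y=\int N^2$ and $V=\int\sum_{T\in\ct_\te}|T|\,d\mu$. By \eqref{L2}, $V\lesssim\eta_0|G|$. If $t(T,\te)$ is the mean of $N$ over the union of the cubes related to $(T,\te)$, then
$$
Y\lesssim\int\sum_{T\in\ct_\te}t(T,\te)|T|\,d\mu .
$$
The pairs with $t(T,\te)\le m$ contribute $O(m\eta_0|G|)=O(\eta_0^{n/d}|G|)$. We may therefore assume that there are $t\in[m,1]$ and subfamilies $\ct'_\te$, on which $t(T,\te)\approx t$, such that
\begin{equation}\label{Y}
Y\lesssim\ell\,t\,V' .
\end{equation}
Here $V'$ and $N'$ are formed from the subfamilies. Note that $\int N'\lesssim V'$.

Extend $N$ by zero, and let $w$ be its average over balls of radius $CR$. If $N'(x)>\eta$, then $\int_{-1}^1w(x+s\bar\te)\,ds\gtrsim t$ for a set of $\te$ of $\mu$-measure greater than $\eta$. A random sample of $\lceil1/\eta\rceil$ points, drawn from $\mu/\|\mu\|$, meets this set with probability at least $1/2$. Averaging \eqref{DP} over such samples gives
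$$
|\{N'>\eta\}|\lesssim\eta^{-1+1/d-\ve}t^{-2}Y .
$$
Integrating over $0<\eta<\eta_0$, we obtain
\begin{equation}\label{low}
\int_{\{N'\le\eta_0\}}N'\lessapprox\eta_0^{1/d}t^{-2}Y .
\end{equation}

Now let
$$
k_\te=\sum_{T\in\ct'_\te}1_T\,\overline{g_\te}\Big(\frac1{|T|}\int_T|g_\te|^2\Big)^{-1/2},\qquad W=\int(\Pi_rk_\te)^\te d\mu .
$$
Only the cubes $T$ related to $Q$ affect $W$ on $Q$. So Lemma \ref{orth} gives $\int_Q|W|^2\lesssim m\int_QN'$, and
$$
E^{1/2}V'\le\iint g_\te k_\te\,du\,d\mu=\int_\Sigma fW\lesssim m^{1/2}\sum_Q|G\cap Q|^{1/2}\Big(\int_QN'\Big)^{1/2}.
$$
The cubes on which $N'>\eta_0$ contribute $O((m/\eta_0)^{1/2}V')$, which is absorbed by the left side if $C_2$ is large. For the other cubes use the Cauchy--Schwarz inequality and \eqref{low}. The result is $(tV')^2\lessapprox\eta_0^{n/d}|G|\,Y$. Together with \eqref{Y}, this proves the lemma.
\end{proof}

We are ready to prove Proposition \ref{main}. Let $p=p_n$, so that $p\ge3$ and $p\ge2n/d$. It is enough to show that
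\begin{equation}\label{goal}
\|Sf\|_p^p\lessapprox m^{2+1/d}|G|\qquad\text{whenever }|f|\le1_G .
\end{equation}
Indeed, Marcinkiewicz interpolation with \eqref{L2} and with the trivial bound on $L^\infty$ then gives all exponents other than $p_n$. One more interpolation gives $p_n$ itself.

We have $Sf=\int a\,(\Pi_rg_\te)^\te d\mu$, and we decompose $g_\te$. The part where $|g_\te|\le m$ produces a function that is $O(m)$ in $L^\infty$. By Lemma \ref{orth} and \eqref{L2}, it is $O(m|G|^{1/2})$ in $L^2$. Its contribution to \eqref{goal} is thus $O(m^p|G|)$, which is acceptable.

Split the rest into the sets $V_{\te,b}=\{b<|g_\te|\le2b\}$, where $b=m,2m,4m,\dots$ and $b\le2$. Let $j_0=\lceil d/\ve\rceil$. If $L$ is large, there are powers of two $R_0,\dots,R_{j_0+1}$ with
$$
R_0\ge\Ga^2r,\qquad R_{j+1}\ge\Ga^{n+4}R_j,\qquad R_{j_0+1}\le1 .
$$
For $u\in V_{\te,b}$, let $\delta_j(u)$ be the density of $V_{\te,b}$ in the dyadic cube of side $R_j$ containing $u$. There is a first $j\le j_0$ with
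$$
\delta_j(u)\le\max(m^d,m^{-\ve}\delta_{j+1}(u)),
$$
since otherwise we would have both $\delta_{j_0}>m^d$ and $\delta_{j_0}\le m^{\ve j_0}$. Let $\ka$ be the power of two for which this maximum lies in $(\ka/2,\ka]$.

There are $O_\ve(\ell^2)$ triples $(b,j,\ka)$. Fix one, and let $U_\te\subset V_{\te,b}$ be the set of points to which it is assigned. Then $U_\te$ has density at most $\ka$ in every dyadic cube of side $\rho=R_j$, and $\ka\le2m^{-\ve}$. It remains to prove \eqref{goal} for
$$
F=\int a(\te)\big(\Pi_r(g_\te1_{U_\te})\big)^\te d\mu .
$$

Take $R=R_{j+1}$, let $\ct_\te$ consist of the cubes $T$ that meet $U_\te$, and let $N$ be the multiplicity of these families. Fix a cube $Q$, and let $J$ be its projection on the $v$-axis. The values of $F$ on $Q$ do not change if we remove from $U_\te$ all cubes $T$ with $Q\not\sim(T,\te)$. We may then restrict $\mu$ to a set of mass $M=N|_Q$. Let $H$ and $I=I_Q$ refer to these reduced data.

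Put $\tau_0=m^{-\ve}\max(m,\ka M)$ and $H_1=H1_{\{H>\tau_0\}}$. On $Q$ we have $|F|\le2b(H+\varphi_r*H)$, and therefore
$$
|F|^p\lesssim(b\tau_0)^{p-2}|F|^2+b^p(H_1+\varphi_r*H_1)^p .
$$
Lemma \ref{orth} gives $\int_Q|F|^2\lesssim mb^2I_Q$. Lemma \ref{inc}, summed over dyadic $\tau\in[\tau_0,1]$, gives
$$
\int_{\R^d\times J}H_1^p\lessapprox m\ka^{1/d}MI_Q .
$$
Since $p\ge3$, we have $\tau_0^{p-2}\lessapprox m+\ka^{1/d}M$. Hence
\begin{equation}\label{loc}
\int_Q|F|^p\lessapprox b^pm\,(m+\ka^{1/d}N|_Q)\,I_Q .
\end{equation}

We sum this over $Q$. By \eqref{L2},
$$
\sum_QI_Q\lesssim\int|U_\te|\,d\mu\lesssim b^{-2}m|G| .
$$
So the first term in \eqref{loc} contributes $\lessapprox m^3|G|$. So does the second if $\ka\le2m^d$.

If $\ka>2m^d$, then $V_{\te,b}$ has density at least $m^\ve\ka/2$ in each $T\in\ct_\te$. Lemma \ref{coarse} then applies with $E=b^2m^\ve\ka/2$. Since $I_Q\lesssim\ka\int_QN$, the second term contributes
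$$
\lessapprox b^pm\,\ka^{n/d}\int_\Sigma N^2\lessapprox b^{p-2n/d}\,m^{1+n/d}|G|\lesssim m^{2+1/d}|G| .
$$
This proves \eqref{goal}, and with it Proposition \ref{main} and Theorem \ref{t1}.

\section{Boundedness of maximal singular integrals}

We turn to Theorem \ref{t2}, keeping the notation of Section 2. Let $p\ge2$ satisfy $\be e(p)>1$, and let $q=p$ or $p'$. Comparing sharp and smooth truncations, we have
$$
T_\Om^*f(x)\le\sup_l\Big|\sum_{k\ge l}\si_k*f(x)\Big|+C\sup_{t>0}t^{-n}\int_{|y|<t}|\Om(y/|y|)f(x-y)|\,dy .
$$
The last term is bounded on $L^q$ by the method of rotations. In the first term it suffices to bound finite sums uniformly. Insert \eqref{dec}. The functions $\si_k*\Phi_{k-1}$ give a maximal Calder\'on--Zygmund operator with smooth kernel, which is bounded on $L^q$.

For the other terms, fix $\la$ and let $Z$ and $U$ be as in \eqref{lac}. The Fourier supports of the $\si_{k,\la}$, $k\in Z$, are so far apart that
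$$
\sum_{k\in Z,\ k\ge l}\si_{k,\la}*f=\Phi_{l-2\la-1}*Uf\qquad\text{for all }l\in Z .
$$
The supremum over $l$ is therefore at most $C\cm(Uf)$. By \eqref{lac}, its $L^q$ norm is $O(A\|f\|_q)$. Summing over the $4\la$ residue classes and then over $\la$ proves Theorem \ref{t2}.

\section{Examples}

We prove Theorem \ref{t3} by placing narrow bumps at short integer vectors in general position. Such vectors were constructed by B\'ar\'any, Harcos, Pach and Tardos \cite{BHPT}, and we recall how.

Let $N$ be a large prime. For $0\le t<N$, consider the integer vectors congruent modulo $N$ to a multiple of $(1,t,\dots,t^d)$. They form a lattice of covolume $N^d$. By Minkowski's theorem it contains a vector $z_t\ne0$ whose entries have modulus at most $N^{d/n}<N$. Any $n$ of the $z_t$ are independent modulo $N$, so their determinant is a nonzero integer. Writing $z_t'=z_t/|z_t|$, we deduce that for each $\xi\in\sn$,
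\begin{equation}\label{gp}
|\xi\cdot z_t'|\gtrsim N^{-d}\qquad\text{for all but at most $d$ values of $t$.}
\end{equation}

Let $\la=N^{1/\be}$. Let $b_{t,\delta}$ be the $L^1$-normalized indicator of the two caps of radius $\delta$ centered at $\pm z_t'$. For signs $\epsilon_t$ to be chosen, put
$$
\Om_N=\frac1N\sum_t\epsilon_t\,(b_{t,e^{-2\la}}-b_{t,e^{-\la}}).
$$
The exceptional values of $t$ in \eqref{gp} contribute $O(\la^\be/N)=O(1)$ to the integral in \eqref{GS}. Hence $\|\Om_N\|_\al\lesssim(\ln N)^\be$.

The multiplier of $T_{\Om_N}$ is $\int\Om_N(\te)\ln(|\xi|/|\xi\cdot\te|)\,d\te$. It is continuous away from the origin and is $O(\la)$. Let $\xi\in\Z^n$ with $0<|\xi|\le e^{\la/2}$. If $\xi\cdot z_t=0$, the $t$-th term of the multiplier equals $\epsilon_t\la'/N$, where $\la'=\la+O(1)$ depends on neither $t$ nor $\xi$. Otherwise $|\xi\cdot z_t|\ge1$, and the term is $O(e^{-\la/2})$.

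By de Leeuw's theorem \cite{dL}, the restriction of this multiplier to $\Z^n\setminus\{0\}$ acts on the functions of mean zero in $L^q(\mathbf T^n)$ with norm at most $\|T_{\Om_N}\|_{q\to q}$. Let $B\subset\mathbf T^n$ be a small cube centered at $0$, of side $1/R$, and put
$$
f_t(x)=\int_0^11_B(x-sz_t)\,ds,\qquad Y=\Big\|\Big(\sum_t\big|f_t-|B|\big|^2\Big)^{1/2}\Big\|_{L^1(\mathbf T^n)} .
$$
Passing from $1_B$ to $f_t$ keeps exactly the frequencies orthogonal to $z_t$. Also $\sum_{|\xi|>e^{\la/2}}|\widehat{1_B}(\xi)|^2\lesssim e^{-\la/2}$. So the multiplier sends $1_B-|B|$ to
$$
\frac{\la'}N\sum_t\epsilon_t(f_t-|B|),
$$
up to an error that is $O(e^{-\la/5})$ in $L^2$. By Khintchine's inequality and duality, the signs can be chosen so that, for $2<p<\infty$,
\begin{equation}\label{lower}
\|T_{\Om_N}\|_{p\to p}\ge\big(c\la N^{-1}Y-Ce^{-\la/5}\big)\,|B|^{-1/p'} .
\end{equation}
We make two choices of $R$.

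First let $R=CN^{1/n}$ with $C$ large. By the pigeonhole principle there is a nonzero $\xi_t\in\Z^n$ orthogonal to $z_t$ with $|\xi_t|\lesssim N^{1/n}$. Then $\|f_t-|B|\|_1\ge|\widehat{1_B}(\xi_t)|\ge|B|/2$. Minkowski's inequality gives $Y\ge N^{1/2}|B|/2$, and \eqref{lower} becomes
\begin{equation}\label{ex1}
\|T_{\Om_N}\|_{p\to p}\gtrsim\la N^{-1/2-1/p}.
\end{equation}

Next let $R^d=N^{1+d/n}$, so that $|B|=N^{-2-1/d}$. The function $f_t$ has integral $|B|$ and is supported in the tube $E_t=B+\R z_t$, where
$$
|B|\le|E_t|\lesssim|z_t|R^{-d}\lesssim1/N .
$$
Moreover $f_t\lesssim|B|/|E_t|$. To see this, let $\gamma$ be the measure of $\{s\in[0,1]:sz_t\in2B\}$. Then $f_t\le\gamma$, while the corresponding average of $1_{3B}$ is at least $\gamma$ on $E_t$.

Keep $N'\gtrsim N/\ln N$ values of $t$ for which the $|E_t|$ are comparable to one number $\varrho$. Over these values put $W=\sum1_{E_t}$ and $F=\sum f_t$. The spectrum of $1_{E_t}$ lies in $z_t^\perp$, and a nonzero frequency lies in at most $d$ of these hyperplanes. Hence
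$$
\int W^2\lesssim(N'\varrho)^2+N'\varrho\lesssim N'\varrho,\qquad
\int FW\lesssim\frac{|B|}{\varrho}\int W^2\lesssim N'|B|=\int F .
$$
So half of $\int F$ comes from points where $W=O(1)$. At such points $F\lesssim(\sum f_t^2)^{1/2}$. It follows that $Y\ge cN'|B|-N^{1/2}|B|$, and \eqref{lower} gives
\begin{equation}\label{ex2}
\|T_{\Om_N}\|_{p\to p}\gtrsim\la N^{-(2+1/d)/p}/\ln N .
\end{equation}

Suppose now that $1/2-1/p>s_n^*(\al)$. This is the same as
$$
\min\Big\{\frac12+\frac1p,\ \frac{2+1/d}p\Big\}<\frac1\be .
$$
Since $\la=N^{1/\be}$, either \eqref{ex1} or \eqref{ex2} shows that $\|T_{\Om_N}\|_{p\to p}/\|\Om_N\|_\al\to\infty$.

The even functions with integral zero and $\|\Om\|_\al<\infty$ form a Banach space. On it, $\Om\mapsto\|T_\Om\|_{p\to p}\in[0,\infty]$ is lower semicontinuous, because $\|T_\Om\|_{2\to2}\lesssim\|\Om\|_\al$. By the uniform boundedness principle, this norm is infinite on a residual set. Intersect these sets for a sequence of $p$ with $1/2-1/p$ decreasing to $s_n^*(\al)$. For $\Om$ in the intersection, interpolation with $L^2$ and duality show that $T_\Om$ is unbounded on $L^p$ whenever $|1/2-1/p|>s_n^*(\al)$. This proves Theorem \ref{t3}.

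\end{document}
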